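\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,stmaryrd}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\dx}{\Delta x}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\lb}[1]{\llbracket #1\rrbracket}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\sT}{\mathsf T}
\newcommand{\sS}{\mathsf S}
\newcommand{\sP}{\mathsf P}
\newcommand{\sR}{\mathsf R}
\newcommand{\sk}{\mathsf k}
\newcommand{\cG}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}

\title{\large\bf Convergence of the Invariant Region Preserving Lax--Friedrichs Scheme to Discontinuous Solutions of Relativistic Hydrodynamics}
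\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For the equations of special relativistic hydrodynamics (RHD), the Lax--Friedrichs scheme with the speed of light as viscosity parameter is known to preserve the physical constraints and a minimum principle on the specific entropy. This paper proves that the scheme converges. In one space dimension, for every fixed CFL number below one and all initial data of small total variation, the numerical solutions converge in $L^1_{\rm loc}$ to the entropy solution of the full $3\times3$ system. The result holds on every finite time interval, through arbitrary interactions of shocks, rarefactions and contact discontinuities. The scheme is not modified, and no bound on the amplitude or the variation of its solution is assumed. We compare the numerical solution, in a weighted relative entropy, with a front tracking function whose fronts follow that solution. An explicit formula for the relative entropy controls arbitrary states, and the minimum entropy principle gives rarefactions a favorable sign. The main new tool is a corrector for the waves that a shock radiates as it crosses the mesh. Its estimates are uniform in the shock speed, so no rationality or Diophantine condition is needed.
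\end{abstract}

\section{Introduction}

Relativistic flows in astrophysics contain shocks and contact discontinuities, and they are computed with shock-capturing schemes. In one space dimension, with the speed of light equal to one, the equations of special relativistic hydrodynamics (RHD) read
\begin{equation}\label{rhd}
\partial_tU+\partial_xF(U)=0,\qquad U=(D,m,E)^\top,\qquad F=(Dv,\ mv+p,\ m)^\top,
\end{equation}
where $D=\rho\cosh\vartheta$, $m=\rho h\cosh\vartheta\sinh\vartheta$ and $E=\rho h\cosh^2\vartheta-p$. Here $\rho$ is the rest-mass density, $p$ the pressure, and $v=\tanh\vartheta$ the velocity. For an ideal gas with adiabatic index $\Gamma\in(1,2]$, the temperature, enthalpy, specific entropy and sound speed are given by
\[
\theta=\frac p\rho,\qquad h=1+\frac{\Gamma\theta}{\Gamma-1},\qquad S=\log(p\rho^{-\Gamma}),\qquad c_s^2=\frac{\Gamma\theta}{h}.
\]
On the admissible set $\mathcal G=\{\rho>0,\ p>0,\ |v|<1\}$ the system is strictly hyperbolic. Its speeds are $\lambda_{1,3}=\tanh(\vartheta\mp\operatorname{artanh}c_s)$, which are genuinely nonlinear, and $\lambda_2=v$, which is linearly degenerate.

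We study the Lax--Friedrichs (LF) scheme
\begin{equation}\label{lf}
\begin{aligned}
U_j^{n+1}&=(HU^n)_j:=U_j^n-\lambda\big(\widehat F(U_j^n,U_{j+1}^n)-\widehat F(U_{j-1}^n,U_j^n)\big),\\
\widehat F(U,V)&=\tfrac12\big(F(U)+F(V)-(V-U)\big),
\end{aligned}
\end{equation}
with fixed $\lambda=\Delta t/\dx$, started from the cell averages of the data $U_0$. Wu \cite[Section 4.1]{Wu} proved that it is invariant region preserving (IRP): for $\lambda\le1$,
\begin{equation}\label{irp}
U_j^n\in\mathcal G,\qquad S(U_j^n)\ge\inf_xS(U_0(x))\qquad\text{for all }j,n.
\end{equation}
This extends Tadmor's minimum entropy principle \cite{Tad} to RHD. The scheme is the building block of the high-order methods in \cite{WT,Wu}; see \cite{XW} for recent entropy stable versions and \cite{WZS} for a survey. Such results guarantee that a computation can be continued. They do not say whether it approaches the physical solution.

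For discontinuous solutions of systems, this question goes back to Lax \cite{Lax}. With data of small variation, convergence is known for Glimm's scheme \cite{Gl}, front tracking \cite{Br}, vanishing viscosity \cite{BB} and the semidiscrete upwind scheme \cite{Bi}. All these proofs bound the total variation of the approximation. For fully discrete conservative schemes that route is obstructed by resonances between the shock speed and the mesh \cite{Se,BBJ}. The classical constructions of discrete shock profiles require rational or Diophantine speeds \cite{MR,LY}. Compensated compactness covers $2\times2$ systems \cite{DP,DCL}, but non-isentropic gas dynamics has too few entropies for it. For that system, the estimates of \cite{BCS} are a posteriori and assume a bound on the numerical variation, while the theory of \cite{FLM} gives strong convergence when the exact solution is regular.

The aim of this paper is to prove the following theorem. Let $U^{\dx}$ be the piecewise constant function defined by \eqref{lf}.

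\begin{theorem}[{\bf Convergence}]\label{main}
Let $\Gamma\in(1,2]$, $\lambda\in(0,1)$ and $U_*\in\mathcal G$. There is $\varepsilon>0$ with the following property. If $\|U_0-U_*\|_{L^\infty}+{\rm TV}(U_0)\le\varepsilon$, and $U$ is the entropy solution of small variation with data $U_0$, then
\[
\lim_{\dx\to0}\ \sup_{0\le t\le T}\|U^{\dx}(t)-U(t)\|_{L^1(-L,L)}=0\qquad\text{for all }T,L>0.
\]
\end{theorem}

To our knowledge, this is the first unconditional convergence theorem for a standard fully discrete conservative scheme, at fixed CFL number, for non-isentropic gas dynamics with general data of small variation.

The proof belongs to the theory of weighted relative entropy with shifts. From Chen, Krupa and Vasseur \cite{CKrV} we take the plan of comparing with a shifted front tracking function, deducing that the limit has small variation, and then applying a uniqueness theorem. Temperature weights at contacts come from \cite{SV}. They were combined with front tracking in \cite{CV,CFK}, for bounded exact solutions with strong traces. The closest earlier work is the inviscid limit of the barotropic Navier--Stokes equations \cite{CKaV}, which rests on the contraction of viscous shocks \cite{KV}.

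Two difficulties are specific to the present problem. First, the numerical solution may a priori approach vacuum, reach large Lorentz factors, or concentrate its energy. We handle such states through an explicit form of the relative entropy and through \eqref{irp}. Second, a discrete shock radiates waves as it crosses cells. Near a resonance these waves decay arbitrarily slowly. Neglecting them causes an error that is small but does not vanish with $\dx$. We subtract them by means of a corrector with a small bounded potential. The corrector is damped wherever the numerical solution is disturbed, and the cost of this damping is paid by the entropy dissipation of the disturbance. The corrector is only a tool of the proof.

Section \ref{s2} collects the entropy identities. Section \ref{s3} treats rarefaction and contact fronts. Sections \ref{s4} and \ref{s5} treat shock fronts. Theorem \ref{main} is proved in Section \ref{s6}, and Section \ref{s7} contains concluding remarks.

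\section{Auxiliary theories for convergence analysis}\label{s2}

Constants $c,C$, and those implied by $\lesssim$ and $O(\cdot)$, depend only on $\Gamma,\lambda,U_*$. We write $\jp x=(1+x^2)^{1/2}$. Let $\mathbb B$ be a closed ball about $U_*$ of small fixed radius $\delta_1$, and let $\frac12\mathbb B$ be the concentric ball of half that radius.

By finite speed of propagation we may assume that $U_0=U_*$ outside a bounded set. Fix $T$. Sums over $j$ run over a fixed large interval, which contains all fronts constructed below and near whose ends $U^n_j=U_*$. Constants $C_T$ may also depend on $T$ and $U_0$.

\subsection{An explicit form of the relative entropy}

We use the entropy pair $\eta=-DS/(\Gamma-1)$, $q=v\eta$, whose entropy variables are
\[
\zeta=\nabla\eta=\theta^{-1}\Big(h-\frac{\theta S}{\Gamma-1},\ \sinh\vartheta,\ -\cosh\vartheta\Big).
\]
The relative quantities are
\begin{align*}
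\eta(U|\bar U)&=\eta(U)-\eta(\bar U)-\zeta(\bar U)\cdot(U-\bar U),\\
q(U|\bar U)&=q(U)-q(\bar U)-\zeta(\bar U)\cdot(F(U)-F(\bar U)).
\end{align*}
Every density $G$ with flux $G^F$ is split into three parts $G^b$, $b\in\{-1,0,1\}$:
\[
G^0=(1-\lambda)G,\qquad G^{\pm1}=\tfrac\lambda2(G\pm G^F).
\]
The parts of $U$ itself are denoted by $M^b(U)$, so that $(HU)_j=\sum_bM^b(U_{j-b})$.

\begin{lemma}[{\bf Explicit form}]\label{explicit}
Let $U,\bar U\in\mathcal G$. Put $z=\vartheta-\bar\vartheta$, $N_\pm=D(1\pm v)$, $\Theta_\pm=\cosh z\pm(\Gamma-1)\sinh z$ and $\Lambda(t)=t-1-\log t$. Then
\begin{equation}\label{cov}
\bar\theta\,\big(\eta,q\big)(U|\bar U)=(D,Dv)\Big[h\cosh z-\bar h-\bar\theta\,\frac{S-\bar S}{\Gamma-1}\Big]-(p-\bar p)(\cosh\bar\vartheta,\sinh\bar\vartheta),
\end{equation}
\begin{equation}\label{sos}
(\eta\pm q)(U|\bar U)=N_\pm\Big[\Lambda\Big(\frac{\bar N_\pm}{N_\pm}\Big)+\frac{\cosh z-1}{\bar\theta}+\frac{\Lambda(\theta\Theta_\pm/\bar\theta)}{\Gamma-1}+\frac{\log\Theta_\pm\mp(\Gamma-1)z}{\Gamma-1}\Big].
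\end{equation}
All four terms in the last bracket are nonnegative.
\end{lemma}

\begin{proof}
Substituting $\zeta$ gives \eqref{cov}. Add or subtract its two components, and use $N_\pm=\rho e^{\pm\vartheta}$, the identity $h\cosh z-\theta e^{\mp z}=\cosh z+\theta\Theta_\pm/(\Gamma-1)$, and
\begin{equation}\label{dS}
S-\bar S=\log\frac{\theta\Theta_\pm}{\bar\theta}-\big(\log\Theta_\pm\mp(\Gamma-1)z\big)+(\Gamma-1)\log\frac{\bar N_\pm}{N_\pm}.
\end{equation}
This gives \eqref{sos}. Finally, $\Theta_\pm=\frac\Gamma2e^{\pm z}+(1-\frac\Gamma2)e^{\mp z}\ge e^{\pm(\Gamma-1)z}$ by convexity.
\end{proof}

The resulting inequality $|q(U|\bar U)|\le\eta(U|\bar U)$ is a global form of the link between thermodynamic stability and causality described in \cite{GAH}.

\begin{lemma}\label{coer}
For $b\in\{-1,0,1\}$ and $U,\bar U\in\mathcal G$:
\begin{enumerate}
\item[(a)] If $U\in\mathbb B$ or $\bar U\in\mathbb B$, then $\eta^b(U|\bar U)\gtrsim\min\{|U-\bar U|^2,1\}$.
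\item[(b)] If $\bar U\in\mathbb B$ and $0<t\le c$, then $|M^b(U)-M^b(\bar U)|\le t^{-1}\eta^b(U|\bar U)+Ct$. Moreover, $E+D|\log D|\lesssim1+\eta(U|\bar U)$.
\item[(c)] $D^b(U)\min\{|S-\bar S|,|S-\bar S|^2\}\lesssim\eta^b(U|\bar U)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If \eqref{sos} is small, then $N_\pm\approx\bar N_\pm$, $\theta\Theta_\pm\approx\bar\theta$, and $(\cosh z-1)/\bar\theta$ is small. Since $\Theta_\pm\le2\cosh z$, this forces $z$ to be small, whichever state lies in $\mathbb B$. Near the diagonal, the first three terms form a positive definite quadratic form. This proves (a).

For (b), choose $U'$ with $\zeta(U')-\zeta(\bar U)$ of length $t$ and in the direction of $M^b(U)-M^b(\bar U)$, and use
\begin{equation}\label{three}
0\le\eta^b(U|U')=\eta^b(U|\bar U)+\eta^b(\bar U|U')-(\zeta(U')-\zeta(\bar U))\cdot(M^b(U)-M^b(\bar U)).
\end{equation}
The bound on $D\log D$ comes from the first term in \eqref{sos}. Part (c) follows from \eqref{dS} and $\Lambda(e^t)\gtrsim\min\{|t|,t^2\}$.
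\end{proof}

\subsection{Entropy dissipation and production at a front}

The entropy dissipation in cell $j$ is
\begin{equation}\label{diss}
d_j^n=\sum_b\eta^b(U^n_{j-b})-\eta(U_j^{n+1})=\sum_b\eta^b(U^n_{j-b}|U_j^{n+1})\ge0 .
\end{equation}
Hence $\sum_j\eta(U^n_j|U_*)$ does not increase, and
\begin{equation}\label{apriori}
\dx\sum_j\big(E_j^n+D_j^n|\log D_j^n|\big)\le C_T.
\end{equation}
We have $N\Lambda(\bar N/N)\ge(\sqrt N-\sqrt{\bar N})^2$ and $2D=N_++N_-$. Thus \eqref{sos} and \eqref{diss} give
\begin{equation}\label{fisher}
\big(\sqrt{D_{j+1}}-\sqrt{D_j}\big)^2\lesssim d_j+d_{j+1}.
\end{equation}
By \eqref{irp}, all numerical states satisfy
\begin{equation}\label{etaE}
|\eta(U)|\lesssim D(1+e^{S/\Gamma})=D+p^{1/\Gamma}\cosh\vartheta\lesssim1+E .
\end{equation}

A \emph{front} consists of states $u_L,u_R$ near $U_*$, weights $a_L,a_R$, and a cutoff $\chi_j^n$ that increases in $j$ from $0$ to $1$. Its \emph{jump} and its \emph{production} are
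\[
G=a_R\eta(\cdot|u_R)-a_L\eta(\cdot|u_L),\qquad \cP^n=\sum_{j,b}(\chi^{n+1}_{j+b}-\chi^n_j)\,G^b(U_j^n).
\]
By \eqref{diss},
\begin{equation}\label{balance}
\sum_j\big[\chi_j^{n+1}G(U_j^{n+1})-\chi_j^nG(U_j^n)\big]=\cP^n-(a_R-a_L)\sum_j\chi_j^{n+1}d_j^n-\lambda G^F(U_*).
\end{equation}

We normalize the right eigenvectors $r_i$ to be orthonormal for $\eta''$, and orient them so that $\nabla\lambda_i\cdot r_i>0$ for $i=1,3$. They are the columns of a matrix $\sR$, whose inverse has rows $l_i$. Strengths of waves are measured along $r_i$. Statements about the first family carry over to the third by the reflection $(x,v)\mapsto(-x,-v)$. In Sections \ref{s3}--\ref{s5}, lengths are measured in cells and times in steps.

\section{Rarefaction and contact fronts}\label{s3}

In this section the weights are the temperatures, $a_L=\theta(u_L)$ and $a_R=\theta(u_R)$, and $s>0$ is the small strength of the wave. Let $\chi_0$ be smooth and nondecreasing, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. We put $R=\delta/\dx$ with $\delta>0$ fixed. The symbol $o(1)$ refers to $\dx\to0$, uniformly in $n$.

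\subsection{An inequality for rarefactions}

\begin{lemma}\label{sign}
Let $\bar U\in\mathbb B$ move along a $1$-rarefaction curve, and let a prime denote $d/d\bar\vartheta$ with $U$ fixed. If $S\ge\bar S-\Gamma$, then
\[
\big(\bar\theta q(U|\bar U)\big)'-\lambda_1(\bar U)\big(\bar\theta\eta(U|\bar U)\big)'\le\min\{0,\ C-cE\}.
\]
\end{lemma}

\begin{proof}
The pair \eqref{cov} is a Lorentz vector. Up to a positive factor, we may therefore evaluate the left side at $\bar\vartheta=0$, where $\lambda_1=-c_s$ with $c_s=c_s(\bar U)$. Along the curve, $\bar S'=0$, $\bar p'=-\bar\rho\bar hc_s$ and $\bar h'=-\bar hc_s$. The left side becomes
\[
\Pi=\rho(\sinh z+c_s\cosh z)\big[\bar hc_s(1+\varsigma)-h\sinh z\big]-(\Gamma-1)\bar p-p,\qquad\varsigma=\frac{S-\bar S}\Gamma\ge-1.
\]
Put $\kappa=1/\bar h$, $\kappa'=1-\kappa$, $t=\sinh z/c_s$, $B=\cosh z+t$ and $\xi=(p/\bar p)^{1/\Gamma}=e^\varsigma\rho/\bar\rho$. Then $c_s^2=(\Gamma-1)\kappa'\le\kappa'$, and
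\begin{equation}\label{Pi}
\Pi/\bar p=\Gamma\xi e^{-\varsigma}B(1+\varsigma-\kappa t)-\xi^\Gamma(1+\Gamma\kappa'Bt)-(\Gamma-1).
\end{equation}
We also have
\begin{equation}\label{Bt}
2Bt=B^2-1+(1-c_s^2)t^2\ge B^2-1+\kappa t^2.
\end{equation}
In particular, $1+\Gamma\kappa'Bt\gtrsim1+t^2$. Since $|B|\lesssim\jp t$ and $e^{-\varsigma}\jp\varsigma^2\lesssim1$, the first term of \eqref{Pi} is at most $C\xi-c\rho\jp t^2$. Hence $\Pi\le C-c(\rho+p)\jp t^2\le C-cE$.

It remains to show $\Pi\le0$. If $B\le0$, then $t<0$ and every term of \eqref{Pi} is nonpositive. Let $B>0$. We have $e^{-\varsigma}(1+\varsigma-\kappa t)\le e^{-\kappa t}$. With $Y=Be^{-\kappa t}$, Young's inequality and $\Gamma\le2$ give
\[
\Gamma\xi Y\le\xi^\Gamma Y^\Gamma+\Gamma-1\le\xi^\Gamma\big(1+\tfrac\Gamma2(Y^2-1)\big)+\Gamma-1.
\]
By \eqref{Bt}, it is enough to prove
\begin{equation}\label{last}
B^2(e^{-2\kappa t}-\kappa')\le\kappa(1+\kappa't^2).
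\end{equation}

Suppose $t\ge-4/3$. Then $B\le e^t\cosh z$. This is clear for $t\ge0$. For $t<0$ it follows from $1-e^{-|t|}\le|t|/(1+|t|/2)$ and $\cosh z\le\jp t\le1+|t|/2$. By convexity, $e^{-2\kappa t}-\kappa'\le\kappa e^{-2t}$. Since $\cosh^2z\le1+\kappa't^2$, we obtain \eqref{last}.

Suppose $t<-4/3$. Then $B>0$ implies $\kappa t^2<1$, so $2\kappa|t|<3/2$ and $e^{2\kappa|t|}-\kappa'\le\kappa(1+5|t|)$. Also $B^2\le(\jp t-|t|)^2\le(1+4t^2)^{-1}$. The left side of \eqref{last} is therefore at most $\kappa$.
\end{proof}

\begin{remark}
The minimum entropy principle is essential here: for fixed $\rho$ and $B<0$, the quantity $\Pi$ tends to $+\infty$ as $S\to-\infty$. For the stability of non-relativistic rarefactions in relative entropy, see \cite{CFL,FKV}.
\end{remark}

\begin{proposition}[{\bf Rarefaction fronts}]\label{rar}
Let $(u_L,u_R)$ be an $i$-rarefaction, and let $\chi_j^n=\chi_0\big((j-X^0-n\lambda\lambda_i(u_R))/R\big)$. Then $\cP^n\le Cs^2+o(1)$.
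\end{proposition}

\begin{proof}
Lemma \ref{sign} applies to all numerical states by \eqref{irp}. Replacing $\lambda_i(\bar U)$ by $\lambda_i(u_R)$ adds $O(s)(1+E)$, by \eqref{etaE}. For small $s$ we have $\min\{0,C-cE\}+Cs(1+E)\lesssim s$. Integration along the curve gives $G^F-\lambda_i(u_R)G\le Cs^2$. Now expand $\chi_0$ to first order in $\cP^n$. The remainder is $O(R^{-2})\sum_j(1+E_j)=o(1)$, by \eqref{apriori}.
\end{proof}

\subsection{Contacts in the discrete mass coordinate}

Write $D_j^b=D^b(U_j^n)$. The scheme defines a mass coordinate by
\[
Y^n_{j+1/2}-Y^n_{j-1/2}=D_j^n,\qquad Y^{n+1}_{j+1/2}=Y^n_{j+1/2}-D_j^1+D_{j+1}^{-1}.
\]
Given a label $Y_0$, let $\chi_j^n$ be the mean of $\chi_0((Y-Y_0)/R)$ over the mass interval of cell $j$. Let $J^n$ consist of the cells within distance $5$ of a cell whose mass interval meets $[Y_0-R,Y_0+R]$.

\begin{proposition}[{\bf Contact fronts}]\label{con}
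If $(u_L,u_R)$ is a contact discontinuity, then $|\cP^n|\lesssim s\sum_{j\in J^n}d_j^n+o(1)$.
\end{proposition}

\begin{proof}
The two states have the same $p$ and $\vartheta$. By \eqref{cov}, $G^b=D^bg(S)$, where $g$ is affine with slope $O(s)$. By \eqref{apriori}, $\max_jD_j=o(R)$, and $J^n$ has at least $c_\delta/\dx$ cells, for some $c_\delta>0$ independent of $\dx$ and $n$.

Cut the mass interval of cell $j$ into consecutive pieces $(j,b)$ of lengths $D_j^{-1},D_j^0,D_j^1$. Exchange each piece $(j,1)$ with its neighbor $(j+1,-1)$. After this, the three pieces $(j-b,b)$ fill the mass interval of cell $j$ at level $n+1$. Let $\widetilde\chi_j^b$ be the mean of the cutoff over the exchanged piece $(j,b)$. Then
\[
\cP^n=\sum_{j,b}D_j^bg(S_j)(\widetilde\chi_j^b-\chi_j^n)+\sum_{j,b}D_j^b\big(g(S_j)-g(S^{n+1}_{j+b})\big)(\chi^{n+1}_{j+b}-\widetilde\chi_j^b).
\]
Each exchange contributes $O(s/R)D_j^1D_{j+1}^{-1}|S_j-S_{j+1}|$ to the first sum. We insert $S_{j+1}^{n+1}$ in this difference. With $t_j=(D_{j-1}+D_j+D_{j+1})/R\le1$, both sums are bounded by
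\[
Cs\sum_{j,b}t_jD^b_{j-b}|S^n_{j-b}-S_j^{n+1}|\lesssim s\sum_j\big(d_j+R^{-2}D_j^3\big),
\]
where only cells of $J^n$ occur. We used $t|x|\le t^2+\min\{|x|,x^2\}$ for $t\le1$, and Lemma \ref{coer}(c).

Since $\sum_{J^n}D_j\lesssim R$, inequality \eqref{fisher} gives $\max_{J^n}D_j\lesssim R/|J^n|+(R\sum_{J^n}d_j)^{1/2}$. Therefore $R^{-2}\sum_{J^n}D_j^3\lesssim R/|J^n|^2+\sum_{J^n}d_j$, and $R/|J^n|^2=o(1)$.
\end{proof}

\section{Shock fronts}\label{s4}

Let $(u_L,u_R)$ be a $1$-shock, with $u_R-u_L=-sr_1(u_L)+O(s^2)$. Let $\sigma$ be its speed in cells per step, so that $\lambda(F(u_R)-F(u_L))=\sigma(u_R-u_L)$. Fix $\sigma_0=\frac\lambda{10}\min_i(\lambda_{i+1}-\lambda_i)(U_*)$. Constants $C_s$ may also depend on $s$.

\begin{theorem}[{\bf Shock fronts}]\label{shock}
There are $K_0,c_0,s_0>0$ with the following property. Let $0<s\le s_0$, $|u_L-U_*|\le s_0$, $a_L=1$ and $a_R=1-Ks$ with $K_0\le K\le4K_0$. There is a nondecreasing function $\chi$, equal to $0$ for $x\le-C/s$ and to $1$ for $x\ge C/s$, such that the following holds. For every solution of \eqref{lf} in $\mathcal G$, every $X^0$ and every $R\ge C_s$, there are positions $X^n$ with $-2\le X^{n+1}-X^n\le\sigma+\sigma_0$ and
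\begin{equation}\label{shockineq}
\sum_{n<\bar n}\Big[\cP^n-\sum_{j\in\mathcal W^n}(1-Ks\chi_j^{n+1})d_j^n+c_0\Big(\sum_{j\in\mathcal W^n}d_j^n-s\Big)_+\Big]\le C_s\Big(R+\frac{\bar n}R\Big)
\end{equation}
for all $\bar n$. Here $\chi_j^n=\chi(j-X^n)$, and $\mathcal W^n=\{j:|j-X^n|\le R\}$ is the \emph{window} of the shock.
\end{theorem}

When $R=\delta/\dx$, the error per step in \eqref{shockineq} vanishes with $\dx$. This section proves a contraction estimate for a corrected solution. Section \ref{s5} constructs the corrector and completes the proof.

Three absolute exponents $p_1,p_2,p_3$ will be fixed in Section \ref{s5}, with $p_3$ chosen last and largest. The corrector has amplitude $A=s^{p_3}$.

\subsection{An approximate profile}

Put $\Delta f(x)=f(x+\frac12)-f(x-\frac12)$, $\beta=\nabla\lambda_1\cdot r_1(u_L)$ and $\nu=(\lambda-\sigma^2)/2>0$. Define $y$ by
\[
y'=\frac{\lambda\beta s}{2\nu}\,y(1-y),\qquad y(0)=\tfrac12 .
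\]
Let $\varpi(x)=e^{-cs|x|}$, where $c$ may decrease finitely many times. Let $\cS$ be the class of functions with $|f^{(m)}|\le C_ms^m\varpi$ for all $m$. The operator $H$ acts on functions of $x\in\mathbb R$ in the obvious way.

\begin{lemma}\label{profile}
There is $\varphi\in u_L+(u_R-u_L)y+s^2\cS$ such that $\varphi(\cdot-\sigma)=H\varphi+\Delta\varrho$ with $\varrho\in As^3\cS$.
\end{lemma}

\begin{proof}
Let $\varphi$ be the mean over $(x-\frac12,x+\frac12)$ of a function $\widetilde\varphi$. The identity then holds with
\[
\varrho=\lambda\widehat F\big(\varphi(x-\tfrac12),\varphi(x+\tfrac12)\big)-\int_0^\sigma\widetilde\varphi(x-t)\,dt-\lambda F(u_L)+\sigma u_L.
\]
Up to terms containing two derivatives, $\varrho$ equals $\lambda(F(\widetilde\varphi)-F(u_L))-\sigma(\widetilde\varphi-u_L)-\nu\widetilde\varphi'$. For $\widetilde\varphi=u_L+(u_R-u_L)y$ we get $\varrho\in s^m\cS$ and $l_1\cdot\varrho\in s^{m+1}\cS$ with $m=2$. Here eigenvectors are taken at $u_L$.

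We now raise $m$ by one. Since $\lambda\lambda_i-\sigma\gtrsim1$ for $i=2,3$, a correction in $s^m\cS$ along $r_2,r_3$ makes $\varrho\in s^{m+1}\cS$. A further correction $s^mfr_1$, with $f\in\cS$, preserves this. It changes $l_1\cdot\varrho$ by $-\nu s^my'(f/y')'+s^{m+2}\cS$. For $g\in s\cS$, the equation $y'(f/y')'=g$ has the solution $f=y'\int_0^xg/y'\in\cS$. So we can achieve $l_1\cdot\varrho\in s^{m+2}\cS$.
\end{proof}

\subsection{The corrected solution}

Suppose that a position $X^n$ and a function $\psi^n:\mathbb R\to\mathbb R^3$ with $|\psi^n|\lesssim A$ are given. At level $n$, the functions $\varphi,\varrho,y,\varpi$ are evaluated at $x-X^n$. Let $\mathfrak c$ be a smooth cutoff, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Omitting $n$, define $V$ and $W$ by
\begin{equation}\label{V}
V=U-\Delta\Psi,\qquad W=V-\varphi,\qquad\Psi_{j+1/2}=t_{j+1/2}\,\sR(\varphi_{j+1/2}+W_j)\,\psi(j+\tfrac12),
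\end{equation}
\[
t_{j+1/2}=\mathfrak c\big(8|j+\tfrac12-X|/R\big)\,\mathfrak c\big(|W_j|/s^{p_1}\big)\,\mathfrak c\big(|W_{j+1}|/s^{p_1}\big).
\]
This equation for $V$ is a contraction in $\ell^\infty$, with constant $O(As^{-p_1})$. We have $|V-U|\lesssim A$, and $V_j=U_j$ unless $|W_j|\le2s^{p_1}$. In particular, $V_j\in\mathcal G$. Moreover,
\begin{equation}\label{f}
V^{n+1}=HV^n+\Delta f^n,\qquad f^n=\Psi^n-\Psi^{n+1}-\lambda\big(\widehat F(U^n)-\widehat F(V^n)\big)=O(A).
\end{equation}
The \emph{residual} is $e^n=f^n-\varrho$, restricted to the window.

Call cell $j$ \emph{regular} at level $n$ if $U^n_{j-1},U^n_j,U^n_{j+1}\in\mathbb B$. Put
\[
g_j=|W_{j+1}-W_j|^2+|W_j-W_{j-1}|^2\ \text{ if $j$ is regular},\qquad g_j=d_j\ \text{ otherwise}.
\]
Lemma \ref{coer}(a) shows that
\begin{equation}\label{irr}
g_j\ge c\quad\text{if $j$ is irregular and one of }U^n_{j-1},U^n_j,U^n_{j+1},U_j^{n+1}\text{ lies in }\tfrac12\mathbb B.
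\end{equation}
At every other irregular cell, $V=U$ at these four points and $f_{j\pm1/2}=0$.

Let $\delta_0\ll\delta_1$ be a constant to be fixed below. Define
\[
\widehat W_j=\min\{|W_j|,\delta_0\},\qquad I=\sum_{\mathcal W}y'\widehat W^2,\qquad\xi^n=X^{n+1}-X^n-\sigma,\qquad\cG=\sum_{\mathcal W}g_j+sI+s\xi^2 .
\]
By \eqref{irr}, $|\widehat W_{j+1}-\widehat W_j|^2\lesssim g_j$. Hardy's inequality therefore gives
\begin{equation}\label{hardy}
s^2\sum_{\mathcal W}\jp{s(j-X)}^{-2}\,\widehat W_j^2\lesssim\cG.
\end{equation}

\subsection{A contraction estimate}

We use the following nonlinear Poincar\'e inequality of Kang and Vasseur. The reduction to it in Step 4 below is a discrete version of their argument.

\begin{lemma}[{\cite[Proposition 3.3]{KV}}]\label{KVlem}
For every $C_1>0$ there is $\delta'>0$ such that, whenever $\int_0^1z^2dy\le C_1$ and $\sqrt{y(1-y)}\,z_y\in L^2(0,1)$,
\[
(1+\delta')\int z^2+\frac23\int z^3+\delta'\int|z|^3\le(1-\delta')\int y(1-y)z_y^2+\frac1{\delta'}\Big(\int z^2+2\int z\Big)^2.
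\]
\end{lemma}

Put $y_0=e^{-\sqrt K}$, and let $\chi$ be $(y-y_0)/(1-2y_0)$ truncated to $[0,1]$. The \emph{core} consists of the cells within distance $10$ of $\{0<\chi<1\}$. Its length is comparable to $\sqrt K/s$. With $a=1-Ksy$, define
\begin{align*}
B(x,V)&=(1-\chi)\eta(V|u_L)+\chi a_R\eta(V|u_R),\qquad\widetilde B(x,V)=a\,\eta(V|\varphi),\\
\mathcal C(x,V)&=\mathfrak c(8|V-U_*|/\delta_1)\,(\widetilde B-B).
\end{align*}
Let $\mathcal L^n=\sum_jB+\sum_{\mathcal W^n}\mathcal C$, evaluated at $(j-X^n,V^n_j)$. Thus the profile is used only for states near $U_*$. Let $\mathcal O^n$ collect the terms $-(1-Ks\chi_j^{n+1})d_j^n$ outside the window and the fluxes of $B$ through the ends of the domain.

\begin{proposition}\label{contr}
If $K_0$ is large and $s_0$ is small, one can choose $X^{n+1}\in[X^n-2,\ X^n+\sigma+\sigma_0]$, depending only on $X^n$ and $V^n$, so that
\[
\mathcal L^{n+1}-\mathcal L^n-\mathcal O^n\le-c\,\cG^n+C\|e^n\|_{\ell^2}^2+C_s/R .
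\]
\end{proposition}

\begin{proof}
We choose constants in the order $C_2,\delta',M,\delta_0,K_0,s_0$. Within this proof, dependence on $K$ and $\delta_0$ is displayed.

{\bf Step 1: the density $B$.} Freeze the position in $B$ at $j-X^{n+1}$, and consider $B(V_j^{n+1})-\sum_bB^b(V^n_{j-b})$. At an irregular cell, this equals $-(1-Ks\chi)g_j+O(Ag_j)$, by \eqref{diss} and \eqref{irr}. At a regular cell, \eqref{f} and Lemma \ref{coer}(a) bound it by
\[
-c\sum_\pm|V_{j\pm1}-V_j|^2+\nabla_VB(V_j)\cdot(\Delta f)_j+C\sum_\pm|f_{j\pm1/2}|^2 .
\]
Sum the middle term by parts. Between regular cells, $\nabla_VB$ changes by $O(|V_{j+1}-V_j|+Ks^2\varpi)$. A boundary term next to an irregular cell $j$ is $O(Ag_j)$. The sum over any interval of cells is therefore at most
\begin{equation}\label{st1}
\sum\big(-cg_j+C|e|^2+CK^2s^4\varpi\big),
\end{equation}
plus the two endpoint terms $\pm\nabla_VB\cdot f$. The remaining part of the increment of $\sum B$ is the production $\cP^n$, evaluated on $V$.

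{\bf Step 2: the density $\mathcal C$.} We have $|\chi-y|+s^{-1}|\chi'-y'|\lesssim\sqrt{y_0}\,\varpi$. With $y$ in place of $\chi$, the densities $B$ and $\widetilde B$ differ by $O(Ks^2\varpi)$ on $\mathbb B$. Hence
\[
|\mathcal C|+|\nabla_V\mathcal C|+s^{-1}|\partial_x\mathcal C|\lesssim\epsilon_Ks\varpi,\qquad\epsilon_K=Ks+Ke^{-\sqrt K/2}.
\]
By \eqref{f} and \eqref{irr}, the increment of $\sum\mathcal C$ over any interval is at most
\begin{equation}\label{st2}
C\epsilon_K\sum\big(g_j+|e|^2+s^2\varpi\big).
\end{equation}
The motion of the window ends costs at most $C_s/R$.

{\bf Step 3: large perturbations.} Suppose that $I\ge C_2K^{-2}$, or that $|W_j|>\delta_0$ at some cell of the core. We take $X^{n+1}=X^n-2$, so that $\chi^{n+1}_{j+b}\ge\chi_j^n$. Identity \eqref{three} and Lemma \ref{coer}(b), with $t=C/K$, give for all states
\begin{equation}\label{Gneg}
G^b\le-\tfrac14Ks\,\eta^b(\cdot|u_L)+Cs/K.
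\end{equation}
Together with \eqref{st1} and \eqref{st2}, this bounds the increment by
\[
-c\sum g_j-cKsI+Cs/K+C\|e\|^2+C_s/R.
\]
Choose $C_2$ so that $I\ge C_2K^{-2}$ implies $cKsI\ge2Cs/K$. If instead $I<C_2K^{-2}$, some cell within $1/s$ of $X$ has $|W|\le\delta_0/2$. A cell at distance $\ell$ with $|W|>\delta_0$ then forces
\begin{equation}\label{exc}
\sum g_j\gtrsim\delta_0^2/(\ell+1/s).
\end{equation}
For a cell of the core, this is at least $c\delta_0^2s/\sqrt K\gg s/K$. In both cases we retain a fixed part of $\sum g_j+s/K$. This proves the claim, because $I+\xi^2\lesssim1$.

{\bf Step 4: small perturbations.} In the remaining case, take the maximal interval of window cells that contains the core and on which $|W|\le\delta_0$. Remove two cells at each end and call the result $J$.

Call a term \emph{negligible} if, for any prescribed $\epsilon>0$, it is at most $\epsilon\cG+C_\epsilon\|e\|^2+C_s/R$ once $K$ is large and then $s$ is small. Each end of $J$ lies at a distance $\ell\gtrsim\sqrt K/s$ from $X$. Either $\ell\ge R-4$, or \eqref{exc} holds. Thus $K^{10}s\varpi(\ell)$ is negligible.

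Outside $J$ the cutoff $\chi$ is constant, and Steps 1 and 2 give $-c\sum_{j\notin J}g_j$ plus negligible terms. On $J$ we have $B+\mathcal C=\widetilde B$ at both levels. The fluxes of $B$ and $\widetilde B$ through the ends of $J$, including the terms with $f$ and $e$, match up to $O(Ks\varpi(\ell))$.

We first compute the increment on $J$ with $\xi=0$. Summation by parts shows that the effect of $\Delta e$ is $O\big(\sum|e|(\sqrt g+Ks^2\varpi|W|+|e|)\big)$. The term $\Delta\varrho$ is added to both $HV$ and $H\varphi$, so its effect is $O(\sum s^3\varpi|W|^2)$. Both are negligible, by \eqref{hardy}. What remains is
\begin{equation}\label{rem}
\sum_J\sum_b\big(a(x+b-\sigma)-a(x)\big)\eta^b(V|\varphi)-\sum_Ja(x-\sigma)\mathcal R_j,
\end{equation}
where $\mathcal R_j=\sum_b\eta^b(V_{j-b}|\varphi_{j-b})-\eta\big((HV)_j|(H\varphi)_j\big)$.

Write $w_i=l_i(u_L)\cdot W$ and $w_\perp=(w_2,w_3)$. The first summand in \eqref{rem} equals $-Ksy'(\lambda q-\sigma\eta)(V|\varphi)+O(Ks^3\varpi|W|^2)$, and
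\[
(\lambda q-\sigma\eta)(V|\varphi)=\frac12\sum_{i=2,3}(\lambda\lambda_i-\sigma)w_i^2+\frac{\lambda\beta}3w_1^3+O\big(|w_\perp||W|^2+|W|^4+s|W|^2\big).
\]

The function $\mathcal R_j$ is smooth and vanishes to second order at $W=0$. If the three values of $\varphi$ coincide, it is the dissipation \eqref{diss} of $V$. If the three values of $W$ coincide, its part of first order in $\varphi'$ is $\lambda\zeta(\varphi)'\cdot\big(F(V)-F(\varphi)-F'(\varphi)W\big)$, as in the continuous relative entropy identity. Consequently
\[
\mathcal R_j=(1+O(\delta_0))\mathcal Q_j-\lambda sy'\Big(\frac\beta2w_1^2+O(|w_\perp||W|+|W|^3)\Big)+O\big(s^2\varpi|W|\sqrt{g_j}+s^3\varpi|W|^2\big).
\]
Here $2\mathcal Q_j$ is the sum over $i$ of the variances of $w_{i,j-b}$, under the probabilities $1-\lambda$ for $b=0$ and $\frac\lambda2(1\pm\lambda_i(u_L))$ for $b=\pm1$. In particular, $\mathcal Q_j\gtrsim g_j$. Write each variance as a sum over pairs and use Jensen's inequality on the one-step differences. The part $i=1$ of $\sum\mathcal Q_j$ is then at least $(\nu-Cs)\sum\big(\frac12(w_{1,j+1}-w_{1,j-1})\big)^2$, summed over the interior of $J$.

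Interpolate the values $-\frac K2(w_{1,j}+w_{1,j+1})$ linearly between the interfaces inside $J$, and extend by constants. Regard the result as a function $z$ of $y\in(0,1)$. Then $\int z^2\le C_1$, where $C_1$ depends only on $C_2$. This fixes $\delta'$.

Replacing sums by integrals produces the negligible errors $Ks\sum y'|W|\sqrt g$, $Ks^2I$ and $Ks\varpi(\ell)$. Young's inequality absorbs the mixed terms with $w_\perp$ into $Ks\sum y'|w_\perp|^2$. We reserve the fraction $\delta'/4$ of $\sum\mathcal Q_j$. Up to negligible terms, \eqref{rem} is then at most
\begin{equation}\label{red}
\begin{aligned}
&\frac{\lambda\beta s}{2K^2}\Big[(1+C\delta_0)\int z^2+\frac23\int z^3+C\delta_0\int|z|^3-\Big(1-\frac{\delta'}4-C\delta_0\Big)\int y(1-y)z_y^2\Big]\\
&\qquad-cKs\sum_Jy'|w_\perp|^2-c\delta'\sum_Jg_j .
\end{aligned}
\end{equation}

We now choose the shift. Let
\[
\mathcal Y=\partial_X\sum_J\widetilde B(j-X,V_j^n)=\sum_J\big[Ksy'\eta(V|\varphi)+a\,\eta''(\varphi)(W,\varphi')\big].
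\]
The same expansions give
\[
\mathcal Y=\frac s{2K}\Big[\int z^2+2\int z+O\Big(K^2\sum_Jy'|w_\perp|^2+\delta_0\int z^2\Big)\Big]+\mathcal Y',
\]
where $\mathcal Y'^2/s$ is negligible. Take $\xi=-M\mathcal Y/s$ with $M=8\lambda\beta/\delta'$. Since $I<C_2K^{-2}$, we have $|\xi|\lesssim M/K$, so the speed constraint holds for large $K$.

The shift changes $\sum_J\widetilde B$ at level $n+1$ by $\xi\mathcal Y$. The error is $O(Ks^2)\big(\xi^2+|\xi|\sum\varpi(\sqrt g+|e|+s|W|)\big)$, which is negligible. Split
\[
\xi\mathcal Y=-\frac{s\xi^2}{2M}-\frac{M\mathcal Y^2}{2s}.
\]
Up to negligible terms, the last term is at most
\[
-\frac{\lambda\beta s}{2K^2\delta'}\Big(\int z^2+2\int z\Big)^2+CMs\sum_Jy'|w_\perp|^2+CM\delta_0^2\frac s{K^2}\int z^2.
\]
Add this to \eqref{red} and apply Lemma \ref{KVlem}, with $\delta_0$ small and $K\gg M$. There remains a negative multiple of $\sum_Jg_j+s\sum_Jy'|W|^2+s\xi^2$, with a coefficient independent of $K$. Together with the contribution from outside $J$, this absorbs the negligible terms.
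\end{proof}

\section{A corrector for the radiated waves}\label{s5}

The choice $\psi=0$ leaves the residual $e=-\varrho$ at every step. We now construct $\psi$ so that $\sum_n\|e^n\|^2$ is absorbed by $\sum_n\cG^n$.

Until Section \ref{resid} we work on the real line, in the frame that moves by $\sigma$ per step. In this frame $X^{n+1}=X^n+\xi^n$. As before, time-independent functions are evaluated at $x-X^n$. We regard as given the numbers $|\xi^n|\le3$ and speed perturbations $\mu^n\in L^2(\mathbb R;\mathbb R^3)$. We assume that $|\mu^n|\lesssim s^{p_1}$ and that $\mu^n$ has its spectrum in $[-1,1]$.

Let $\sS f=f(\cdot+\sigma)$, $\Delta_0f=\frac12(f(\cdot+1)-f(\cdot-1))$ and $\sT_vf=f-\lambda v\Delta_0f+\frac\lambda2\Delta^2f$. For $|v|<1$, the operator $\sT_v$ is an average with positive weights. Let $\sT^n$ act on the $i$th component by $\sT_{\lambda_i(\varphi)+\mu_i^n}$. With $\Psi_0=\sR(\varphi)\psi$, define
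\begin{equation}\label{Phi}
\Phi^n(\psi)=\sS\Big[\sR(\varphi(\cdot-\sigma))^{-1}\big\{\Psi_0-\lambda\widehat F(\varphi+\Delta\Psi_0)+\lambda\widehat F(\varphi)-\varrho\big\}-\lambda\operatorname{diag}(\mu^n)\Delta_0\psi\Big].
\end{equation}
The arguments of $\widehat F$ are taken at $x\pm\frac12$. If $W$, $\xi$ and $\mu$ vanish and $t=1$, then $\psi^{n+1}=\Phi^n(\psi^n)$ is exactly the condition $e^n=0$.

Expanding \eqref{Phi} gives $\Phi^n(\psi)=\sS(\sT^n\psi+\cN^n(\psi))$, where
\begin{equation}\label{N}
\cN(\psi)=\mathsf B_0\psi+\sum_\pm\mathsf B_\pm\Delta\psi(\cdot\pm\tfrac12)+\widetilde\varrho+\cN_2(\psi),\qquad\mathsf B_0,\mathsf B_\pm\in s^2\cS,\quad\widetilde\varrho\in As^3\cS .
\end{equation}
Since $F$ is analytic, $\cN_2$ is a power series in $\Delta\Psi_0(\cdot\pm\frac12)$ that starts with quadratic terms. Also $\mathsf B_0\in\sR^{-1}(\sigma-\lambda F'(\varphi))\sR(\varphi)'+s^3\cS$, so the first row of $\mathsf B_0$ lies in $s^3\cS$. We put $\varsigma_1=s$ and $\varsigma_2=\varsigma_3=1$. These are the sizes of the three wave speeds relative to the shock.

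\subsection{Harmonics and majorants}

The mesh generates frequencies near $2\pi k$, $k\in\mathbb Z$. We write such a frequency as $2\pi k+t$. Let $\sP_k$ be a smooth partition of unity in frequency, with symbol even in $t$, equal to $1$ for $|t|\le3\pi/4$ and to $0$ for $|t|\ge5\pi/4$. Let $\sP_k^\flat$ be a similar multiplier, with symbol $1$ for $|t|\le\frac12$ and $0$ for $|t|\ge1$. We write $f_k=\sP_kf$.

Fix a kernel $\sk$ comparable to $\jp x^{-4}$, with integral one and spectrum in $[-1,1]$. Bernstein's inequalities give
\begin{equation}\label{bern}
|f_k|\lesssim\sk*|f_k|,\qquad|(\partial_x-2\pi{\rm i}k)f_k|+|(1-\sP_k^\flat)f_k|\lesssim\sk*|\Delta f_k| .
\end{equation}

The $k$th harmonic radiates at the frequency $\omega_k=\operatorname{dist}(2\pi k\sigma,2\pi\mathbb Z)$. Up to powers of $s$, its wavelength is $1/\omega_k$ and its decay length is $1/\omega_k^2$. We build these scales into a majorant. Let $\mathfrak p_\ell(x)=\ell/(\pi(\ell^2+x^2))$, and define
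\[
\pi_k=\mathfrak p_{1/s}+\int_0^1\big(\mathfrak p_{(1+u/\omega_k)/s}+\mathfrak p_{(1+u/\omega_k^2)/s}\big)du,\qquad\gamma_k=\sum_lc_{kl}\pi_l,\qquad c_{kl}=\jp l^{-2}+\jp{k-l}^{-2}.
\]
The integral is omitted if $\omega_k=0$. Put $\gamma_*=s\jp{sx}^{-2}$ and $A_k=A\jp k^{-4}$. Since $\mathfrak p_\ell*\mathfrak p_{\ell'}=\mathfrak p_{\ell+\ell'}\le\mathfrak p_\ell+\mathfrak p_{\ell'}$, the following bounds hold uniformly in $k$ and $\sigma$:
\begin{equation}\label{gam}
\begin{gathered}
\|\gamma_k\|_{L^1}\lesssim1,\quad\gamma_*\lesssim\gamma_k\lesssim s\jp{sx}^{-1},\quad|\gamma_k^{(m)}|\le C_ms^m\jp{sx}^{-m}\gamma_k,\quad\gamma_k*\gamma_k\lesssim\gamma_k,\\
\sum_lc_{kl}c_{lm}\lesssim c_{km},\qquad A_lA_{k-l}\lesssim AA_kc_{kl}^2 .
\end{gathered}
\end{equation}

\begin{lemma}[{\bf Barriers and weights}]\label{bar}
There are functions $\mathfrak b_{ik},\mathfrak w_{ik}$, with values in $[1,C]$ and derivatives $O(\gamma_k)$, such that
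\[
\sS\sT_{\lambda_i(\varphi)}\mathfrak b_{ik}\le\mathfrak b_{ik}-\varsigma_i\gamma_k,\qquad(\sS\sT_{\lambda_i(\varphi)})^*\mathfrak w_{ik}\le\mathfrak w_{ik}-\varsigma_i\gamma_k .
\]
\end{lemma}

\begin{proof}
Let $b=\lambda\lambda_i(\varphi)-\sigma$. For $i=2,3$ we have $b\gtrsim1$ and $|b'|\lesssim s\gamma_k$. So multiples of $1+\int_{-\infty}^x\gamma_k$ and of $1+\int_x^\infty\gamma_k$ suffice.

For $i=1$ we have $b=\nu y''/y'+O(s^2)$ and $b'=-\lambda\beta sy'+O(s^2\gamma_*)$. On the functions chosen next, the two operators minus the identity act as $\nu f''-bf'$ and $\nu f''+(bf)'$, up to $O(s^2\gamma_k)$. Take $\nu\mathfrak b'=-2sy'\int_0^x\gamma_k/y'$. Then $|\mathfrak b'|\lesssim\gamma_k$ and $\nu\mathfrak b''-b\mathfrak b'=-(2+O(s))s\gamma_k$.

For $\mathfrak w$ take a multiple of $C'+\int_0^x\tanh(su)\gamma_k(u)\,du$. The expression $\nu\mathfrak w''+b\mathfrak w'$ is at most $-cs\gamma_k$ for $|sx|\ge C$, and it is $O(s\gamma_k)$ elsewhere. There the term $b'\mathfrak w$ dominates if $C'$ is large.
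\end{proof}

Define
\[
\lb f_k=\sum_l\jp{k-l}^{-8}\,\sk*|f_l|,\qquad N_k=\sum_lc_{kl}A_l^{-2}\,\sk*|\Delta\psi_l|^2 .
\]

\begin{lemma}\label{harm}
Let $\mathsf B\in s\cS$, and let $|\psi_l|+|\dot\psi_l|\lesssim A_l$ for all $l$. Then
\[
|\sP_k(\mathsf Bf)|\lesssim\gamma_*\lb f_k,\qquad|[\sP_k,\sT^n]f|\lesssim(s\gamma_*+\sk*|\mu'|)\lb{\Delta f}_k,\qquad|\sP_k\cN_2(\psi)|\lesssim AA_k(N_k+\gamma_k).
\]
The same bounds hold for $\sP_k^\flat$. With $h_l=\sum_m\jp{l-m}^{-4}\big(\sk*|\sP_m\Delta(\sR(\varphi)\dot\psi)|^2\big)^{1/2}$,
\[
\big|\sP_k\big(\cN_2(\psi+\dot\psi)-\cN_2(\psi)\big)\big|\lesssim\sum_l\Big(A_lc_{kl}^{-1/2}(N_k+\gamma_k)^{1/2}+h_l\Big)h_{k-l}.
\]
\end{lemma}

\begin{proof}
The multipliers have modulated Schwartz kernels. Integration by parts bounds the kernel of the map $f_l\mapsto\sP_k(\mathsf Bf_l)$ by $C\jp{k-l}^{-8}\gamma_*(x)\sk(x-x')$. For the commutator, replace $\mathsf B(x')$ by the difference of the speeds at $x'$ and $x$. In the same way,
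\[
|\sP_l\Delta\Psi_0|\lesssim\lb{\Delta\psi}_l+s\gamma_*A_l\lesssim A_l(N_l+\gamma_l)^{1/2}.
\]

In a term of degree $m$ of $\cN_2$, expand the coefficient and all factors into harmonics. Only indices whose sum is within $O(m)$ of $k$ contribute. Keep two factors, and bound the harmonics of the others by $CA_l$. The weight $\jp l^{-4}$ is stable under convolution, and the sum over $m$ converges because $A$ is small. We obtain
\[
|\sP_k\cN_2|\lesssim\sum_{l,l'}\jp{k-l-l'}^{-4}A_lA_{l'}(N_l+\gamma_l)^{1/2}(N_{l'}+\gamma_{l'})^{1/2}\lesssim\sum_lA_lA_{k-l}(N_l+\gamma_l).
\]
Now use \eqref{gam}, which gives $\sum_lc_{kl}(N_l+\gamma_l)\lesssim N_k+\gamma_k$. For the difference, one of the kept factors is $\Delta(\sR\dot\psi)$, and we use $N_l+\gamma_l\lesssim c_{kl}^{-1}(N_k+\gamma_k)$.
\end{proof}

\subsection{Construction and uniform bounds}

Let $C_3$ be a large constant. Starting from $\psi^0=0$, define
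\begin{equation}\label{psi}
\begin{aligned}
\kappa_k^n&=C_3\,\sk*\Big(|(\mu^n)'|+(|\mu^n|+|\xi^n|)\gamma_k+\sqrt A\,(N_k^n-s^{-p_2}\gamma_k)_+\Big),\\
\psi^{n+1}&=\Phi^n(\psi^n)-\sum_k\kappa_k^n\,\sP_k^\flat\Phi^n(\psi^n).
\end{aligned}
\end{equation}
The function $\psi^n$ is real. Since $\kappa_k$ has its spectrum in $[-1,1]$, the $k$th damping term affects only the $k$th harmonic. Writing $\Phi=\Phi^n(\psi^n)$, we have
\begin{equation}\label{psik}
\psi_k^{n+1}=(1-\kappa_k)\Phi_k+\kappa_k(1-\sP_k^\flat)\Phi_k .
\end{equation}
The definition also gives $\sk*\kappa_k+|\kappa_k'|\lesssim\kappa_k$ and
\begin{equation}\label{kap}
\sk*|\mu'|+(\sk*|\mu|+|\xi|)\gamma_k\lesssim\kappa_k/C_3,\qquad N_k\lesssim s^{-p_2}\gamma_k+A^{-1/2}\kappa_k .
\end{equation}

\begin{lemma}\label{unif}
For all $n$, the components of $\psi_k^n$ satisfy $|\psi^n_{ik}|\le A_k\mathfrak b_{ik}$. Moreover, $|\Delta\psi_k^n|\le s^{1/3}A_k$ and $\kappa^n_k\lesssim C_3s$.
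\end{lemma}

\begin{proof}
Assume the first two bounds up to level $n$. Then $N_k\lesssim1$, which gives the third. Lemma \ref{harm}, \eqref{N} and \eqref{kap} give
\begin{equation}\label{src}
|\Phi_{ik}-\sS\sT^n\psi_{ik}|\lesssim A_k\big(s^{1/3}\varsigma_i\gamma_k+\kappa_k/C_3\big).
\end{equation}
Hence $\Phi_{ik}$ and $\psi^{n+1}_{ik}$ both equal $\sS\sT_{\lambda_i(u_L)}\psi^n_{ik}+O(C_3sA_k)$. For constant $v$, the operator $\sT_v$ is the transition operator of an aperiodic random walk, so $\|\Delta\sT_v^m\|_{L^\infty\to L^\infty}\lesssim\jp m^{-1/2}$. Duhamel's formula over the last $\lceil1/s\rceil$ steps, or back to level zero, gives
\[
|\Delta\Phi_k|+|\Delta\psi_k^{n+1}|\lesssim C_3s^{1/2}A_k.
\]
This proves the second bound.

Since $\sT^n$ is positive, Lemma \ref{bar} and \eqref{src} give $|\Phi_{ik}|\le A_k(\mathfrak b_{ik}+C\kappa_k/C_3)$. By \eqref{psik} and \eqref{bern}, $|\psi_{ik}^{n+1}|\le A_k(\mathfrak b_{ik}-\kappa_k/2)$. Translating $\mathfrak b_{ik}$ by $\xi^n$ changes it by $O(|\xi|\gamma_k)=O(\kappa_k/C_3)$. This closes the induction.
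\end{proof}

\subsection{Estimate of the damping}

Fix $\bar n$, and let $\|\cdot\|$ be the norm of $\ell^2(\{n<\bar n\};L^2(\mathbb R))$. The function $Z^n=\Phi^n(\psi^n)-\psi^n$ measures how far the corrector is from being steady. Put
\[
\fk=\sup_k\|\kappa_k\|,\qquad\fz^2=\sup_kA_k^{-2}\Big(\|\Delta Z_k\|^2+\sum_i\|(\varsigma_i\gamma_k+\kappa_k)^{1/2}Z_{ik}\|^2\Big),
\]
\[
\fg^2=1+\sum_{n<\bar n}|\xi^n|^2+\|\mu'\|^2+\|\jp{x-X}^{-1}\mu\|^2+\sum_{n<\bar n-1}\|\mu^{n+1}-\mu^n\|_{L^2}^2 .
\]
These numbers are finite, since Lemma \ref{harm} gives $\sup_kA_k^{-1}\|\psi_k^n\|_{L^2}<\infty$ by induction on $n$. Define
\[
\tn f_k=\inf\big\{L:\ |f|\le L\gamma_k+f'\ \text{ for some $f'$ with }\|f'\|\le L(1+\fk+\fz)\big\}.
\]
By \eqref{gam}, convolution with a kernel bounded by $s^{-C}\gamma_k$ has norm $O(s^{-C})$ for $\tn\cdot_k$. This includes $\mathfrak p_\ell$ whenever $\ell$ is within a fixed power of $s$ of $1$, $1/\omega_k$ or $1/\omega_k^2$.

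\begin{lemma}[{\bf Second differences}]\label{second}
There is an absolute exponent $C$ such that, for $p_1$ large,
\[
\tn{\Delta^2\psi_k}_k\le s^{-C}A_k,\qquad\tn{N_k}_k\le s^{-C}.
\]
The exponent does not depend on $p_1,p_2,p_3$.
\end{lemma}

\begin{proof}
Fix $k$ and $i$. Write $\omega=\omega_k$ and drop the index on the norm.

{\bf Step 1: localization.} Let $\chi_+=\int_{-\infty}^{x-X^n}\sk$ and $\chi_-=1-\chi_+$. Put $u=\chi_\pm\psi_{ik}$, and let $v$ be the value of $\lambda_i$ at the corresponding end state. The spectrum of $u$ lies in $|t|\le5$. By \eqref{psik} and \eqref{src},
\begin{equation}\label{ueq}
u^{n+1}=\sS\sT_{v+\mu_i}u^n+f^n,\qquad\tn f\le s^{-C}A_k.
\end{equation}
Since $\psi_k^{n+1}-\psi_k^n=Z_k+O(A_k\kappa_k)$, we also have
\begin{equation}\label{udot}
\tn{\Delta(u^{n+1}-u^n)}\le s^{-C}A_k .
\end{equation}

{\bf Step 2: radiating frequencies.} Cover $\{s\omega\le|t|\le s^{-3}\omega,\ |t|\le5.5\}$ by $O(\log(1/s))$ bands $|t-t_0|\le\delta_3|t_0|$, where $\delta_3$ is a small constant. If $\omega=0$ there are no bands. Take a smooth partition of unity on this set, subordinate to the bands, and let $\mathsf Q$ be the sum of its multipliers.

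Let $\tilde u$ be the part of $u$ in one band. It satisfies \eqref{ueq} with a new source that obeys the same bound. Indeed, after a summation by parts, the commutator with $\mu_i\Delta_0$ is $O(A_k\,\mathfrak p_{1/|t_0|}*|\mu'|)$. Bound the source by $s^{-C}A_k\gamma_k+f'$, with $\|f'\|\le s^{-C}A_k(1+\fk+\fz)$.

Put $\tau=4\sin^2(t_0/2)$, which is comparable to $t_0^2$. On the band, $\Delta^2\tilde u=-\tau\tilde u+\tau\,\mathsf K*\tilde u$, with $|\mathsf K|\lesssim\delta_3\,\mathfrak p_{1/(\delta_3|t_0|)}$. For a small constant $\nu_0$, the operator $\sT'=\sT_{v+\mu_i}-\nu_0\Delta^2-\nu_0\tau$ has positive weights with sum $1-\nu_0\tau$. Thus
\begin{equation}\label{band}
|\tilde u^{n+1}|\le\sS\big(\sT'|\tilde u^n|+\nu_0\tau|\mathsf K|*|\tilde u^n|\big)+s^{-C}A_k\gamma_k+f'.
\end{equation}

Let $\ell=C'/\tau$ and $\bar u=s^{-C''}A_k\tau^{-1}\mathfrak p_\ell*\gamma_k$, with $C'$ and $C''$ large. For $|x-X|\le\ell$ we have $\mathfrak p_\ell*\gamma_k\gtrsim s\tau$, so $|\tilde u|\le\bar u$ there. For $|x-X|\ge\ell/2$ we have $\mathfrak p_\ell*\gamma_k\gtrsim\gamma_k$. Everywhere, $|\bar u'|\le\bar u/\ell$ and $|\mathsf K|*\bar u\lesssim\delta_3\bar u$. Hence, in the second region, $\bar u$ is a supersolution of \eqref{band} without $f'$.

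The excess $u_+=(|\tilde u|-\bar u)_+$ therefore satisfies \eqref{band} without the term containing $\gamma_k$. The weights of the adjoint of $\sT'$ have sum $1-\nu_0\tau+\lambda\Delta_0\mu_i$, and $u_+\lesssim A_k$. Jensen's inequality gives
\[
\|u_+^{n+1}\|_{L^2}\le(1-\tfrac12\nu_0\tau)\|u_+^n\|_{L^2}+CA_k\|(\mu^n)'\|_{L^2}+\|f'^{\,n}\|_{L^2}.
\]
So $\tau\|u_+\|\le s^{-C}A_k(1+\fk+\fz)$. Also $\tau\bar u\le s^{-C}A_k\gamma_k$. Summing over the bands gives $\tn{\mathsf Q\Delta^2u}\le s^{-C}A_k$.

{\bf Step 3: the other frequencies.} The symbol of $\sS\sT_v-1$ is
\[
\Sigma(t)=e^{{\rm i}\sigma(2\pi k+t)}\big(1-\lambda+\lambda\cos t-{\rm i}\lambda v\sin t\big)-1 .
\]
For $|t|\le6$ we have $|\Sigma(t)|\gtrsim t^2$ and $|\Sigma(t)-\Sigma(0)|\gtrsim t^2$. Moreover, $|\Sigma(0)|$ is comparable to $\omega$, and $|\Sigma'(0)|=|\lambda v-\sigma|\gtrsim s$. It follows that $|\Sigma(t)|\ge s^C(|t|+\omega)$ on the support of $1-\mathsf Q$ in $|t|\le5.5$.

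Consider the multiplier $\mathsf M=(1-\mathsf Q)\Delta/\Sigma$, cut off smoothly between $|t|=5$ and $|t|=5.5$. The symbol of $\Delta/(\Sigma-\Sigma(0))$, with the same cutoff, is smooth, and its first few derivatives are bounded by $s^{-C}$. The $m$th derivative of the difference of the two symbols is at most $s^{-C}\omega(|t|+\omega)^{-1-m}$, for $m\le3$. A dyadic decomposition bounds the kernel of $\mathsf M$ by
\[
s^{-C}\Big(\mathfrak p_1+\sum_{1\le2^m\le1/\omega}2^m\omega\,\mathfrak p_{2^m}\Big)\le s^{-C}\gamma_k .
\]
By \eqref{ueq},
\[
(1-\mathsf Q)\Delta^2u^n=\mathsf M\Delta\big(u^{n+1}-u^n+\lambda\sS(\mu_i\Delta_0u^n)-f^n\big).
\]
With \eqref{udot} and Step 2, this gives $\tn{\Delta^2u}\le s^{-C}A_k+s^{p_1-C}\tn{\Delta^2u}$. The norm is finite. We fix $p_1>C+1$ and obtain the first claim.

{\bf Step 4: interpolation.} Let $\mathcal M(x)$ be the largest mean of $|\Delta^2\psi_k|$ over the points $x+\frac12,\dots,x+L-\frac12$, for $1\le L\le1+|x-X|/2$. For each such $L$ we have $|\Delta\psi_k(x)|\lesssim A_k/L+L\mathcal M(x)$. Optimizing in $L$,
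\[
|\Delta\psi_k|^2\lesssim A_k^2\jp{x-X}^{-2}+A_k\mathcal M .
\]
This maximal operator is bounded on $L^2$, and it maps $\gamma_k$ to $O(\gamma_k)$ by \eqref{gam}. Hence $\tn{\,|\Delta\psi_k|^2}_k\le s^{-C}A_k^2$. Summing with the weights $c_{kl}$ gives the second claim.
\end{proof}

We fix $p_2$ larger than the exponent in Lemma \ref{second}. Then \eqref{psi} implies
\begin{equation}\label{kz}
\fk\lesssim\fg+\sqrt A\,s^{-p_2}(1+\fk+\fz).
\end{equation}
From now on, exponents $C$ may depend on $p_1$ and $p_2$, but not on $p_3$.

\begin{lemma}[{\bf Energy estimate}]\label{energy}
For $p_3$ large, $\fk+A^{1/4}\fz\le s^{-C}\fg$.
\end{lemma}

\begin{proof}
Fix $k$. Write $\kappa=\kappa_k^n$, $\sT=\sT^n$, $u=\sP_k^\flat\Phi$ and $\dot\psi=\psi^{n+1}-\psi^n$. Then $\dot\psi_k=Z_k-\kappa u$, so for every $l$
\begin{equation}\label{pdot}
\|\Delta\dot\psi_l\|+\sqrt s\,\|\gamma_*^{1/2}\dot\psi_l\|\lesssim A_l(\fz+\fk).
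\end{equation}
We have $Z_k^{n+1}=\sP_k(\Phi^{n+1}(\psi^{n+1})-\Phi)+\kappa u$ and $(\sS\sT-1)\Phi=\sS\sT Z-\sS\cN$. These identities give
\begin{equation}\label{Zeq}
Z_k^{n+1}=(1-\kappa)\sS\sT Z_k+[\kappa,\sS\sT]u+\mathcal F,
\end{equation}
where
\begin{align*}
\mathcal F={}&\sS[\sP_k,\sT]\dot\psi+\sS\sP_k(\sT^{n+1}-\sT)\psi^{n+1}+\sS\sP_k\big(\cN^{n+1}(\psi^{n+1})-\cN^n(\psi^n)\big)\\
&+\kappa\,\sS\sT(1-\sP_k^\flat)Z_k+\kappa\,\sS\big(\sP_k^\flat\cN^n(\psi^n)+[\sP_k^\flat,\sT]\psi^n\big).
\end{align*}

We claim that $|\mathcal F_i|\le(\varsigma_i\gamma_k+\kappa)^{1/2}\mathcal F'+\mathcal F''$, where, over $n<\bar n-1$,
\begin{equation}\label{Fb}
\|\mathcal F'\|\lesssim A_k\big(\sqrt s\,\fz+s^{-C}A^{-1/4}(\fg+\fk)\big),\qquad\|\mathcal F''\|_{\ell^1L^1}\lesssim A_k\big(\fg+A(\fz+\fk)\big)(\fz+\fk).
\end{equation}
We check the terms using Lemma \ref{harm}, \eqref{pdot}, and the following consequence of \eqref{kap}:
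\[
(N_k+\gamma_k)^{1/2}\le s^{-C}A^{-1/4}(\varsigma_i\gamma_k+\kappa)^{1/2}.
\]
\begin{itemize}
\item The first commutator and the terms with $\mathsf B_\pm$ are $O\big((s\gamma_*+\kappa)\lb{\Delta\dot\psi}_k\big)$. The fourth term is $O(\kappa\,\sk*|\Delta Z_k|)$. Since $\gamma_*,\kappa\lesssim s$, they contribute $\sqrt sA_k(\fz+\fk)$ to $\|\mathcal F'\|$.
\item The term with $\mathsf B_0$ is $O(\varsigma_is\gamma_*\lb{\dot\psi}_k)$. It contributes the same amount.
\item Translating the coefficients by $\xi$ gives $O(A_k|\xi|\gamma_*)$. The last term of $\mathcal F$ is $O(A_k\kappa(\gamma_k+\kappa))$. These contribute $s^{-C}A_k(\fg+\fk)$.
\item The change of $\mu$ gives $(\sk*|\mu^{n+1}-\mu^n|^2)^{1/2}$ times the sum of $A_kN_k^{1/2}$ and $\sum_{|l-k|\le1}(\sk*|\Delta\dot\psi_l|^2)^{1/2}$. The first product is included in $\mathcal F'$ and the second in $\mathcal F''$.
\item In the difference of $\cN_2$ we have $\|h_l\|\lesssim A_l(\fz+\fk)$. Its first part contributes $s^{-C}A^{3/4}A_k(\fz+\fk)$ to $\|\mathcal F'\|$. Its second part is included in $\mathcal F''$.
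\end{itemize}
This proves \eqref{Fb}.

Square the $i$th component of \eqref{Zeq} and integrate against $\mathfrak w^{n+1}=\mathfrak w_{ik}(x-X^{n+1})$. Write $Z$ for $Z_{ik}^n$. Since $\sT$ is an average, $|\sT Z|^2\le\sT|Z|^2-c|\Delta Z(\cdot+\frac12)|^2$. Lemma \ref{bar} and \eqref{kap} give
\[
(\sS\sT)^*\mathfrak w^{n+1}\le\mathfrak w^n-\varsigma_i\gamma_k+C\kappa/C_3.
\]
By \eqref{bern}, $|\sS\sT Z|=|Z|+O(\sk*|\Delta Z|)$. For $C_3$ large and $s$ small, it follows that
\[
\int\mathfrak w^{n+1}(1-\kappa)^2|\sS\sT Z|^2\le\int\mathfrak w^n|Z|^2-c\int\big(|\Delta Z|^2+(\varsigma_i\gamma_k+\kappa)|Z|^2\big).
\]

The commutator $[\kappa,\sS\sT]u$ is $O(A_k\kappa)$, which controls its square. Its product with the main term needs an integration by parts. The commutator is a sum of three terms. Each is the product of a weight of $\sT$, a translate of $u$, and a difference $\kappa(x)-\kappa(x+\sigma-b)=\partial_x\tilde\kappa$, where $|\tilde\kappa|\lesssim\kappa$. In the product of $u$ with $\overline{\sS\sT Z}$, the factors $e^{\pm2\pi{\rm i}kx}$ cancel. By \eqref{bern}, the cross term is therefore at most
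\[
C\int\kappa\Big[\big(A_k(\gamma_k+\kappa+N_k^{1/2})+\sk*|\Delta Z|\big)\big(|Z|+\sk*|\Delta Z|\big)+A_k\,\sk*|\Delta Z|\Big].
\]
The first part has the form covered by $\mathcal F'$. The second sums to $O(A_k^2\fk\fz)$.

Finally, $|Z|+|\mathcal F|\lesssim A_k$, so $\mathcal F''$ enters only through $A_k\|\mathcal F''\|_{\ell^1L^1}$. Also $\|Z_k^0\|_{L^2}\lesssim A_k$. Sum over $n<\bar n-1$; the final energy controls the last level. Take the supremum over $k$ and use Young's inequality. We obtain
\[
\fz\le s^{-C}A^{-1/4}(\fg+\fk).
\]
Substituting in \eqref{kz} gives $\fk\lesssim\fg+s^{-C}A^{1/4}(\fg+\fk)$. The claim follows for $p_3$ large.
\end{proof}

\subsection{Proof of the shock estimate}\label{resid}

\begin{proof}[Proof of Theorem \ref{shock}]
We return to the frame of the mesh. Given $X^n$ and $\psi^n$, equation \eqref{V} defines $V^n$, and Proposition \ref{contr} defines $\xi^n$. Put $\mu^n=\sk*\widehat\mu^n$, where $\widehat\mu$ is constant on cells and
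\[
\widehat\mu_{i,j}=\mathfrak c(3|j-X|/R)\,\mathfrak c\big(|W_j|/(2s^{p_1})\big)\big(\lambda_i(V_j)-\lambda_i(\varphi_j)\big).
\]
Then \eqref{psi} defines $\psi^{n+1}$. Lemma \ref{unif} gives $|\psi^n|\lesssim A$, so the construction continues for all $n$.

On the window, let $\fh_j^2=g_j+\jp{j-X}^{-2}(\widehat W_j^2+\xi^2)+R^{-2}$. For mesh functions, $\|\cdot\|$ denotes the $\ell^2$ norm in $j$ and $n<\bar n$. By \eqref{hardy},
\begin{equation}\label{hD}
\|\fh\|^2\lesssim s^{-2}\sum_{n<\bar n}\cG^n+\bar n/R.
\end{equation}
In the pointwise bounds below, right sides are summed over a bounded number of neighboring cells.

At a regular cell, \eqref{f} and Lemma \ref{profile} give $|W_j^{n+1}-W_j^n|\lesssim\fh+|e|$. Together with \eqref{irr}, this bounds the space and time differences of $\widehat\mu$. Hence
\begin{equation}\label{gb}
\fg+\big\|\mu(j+\tfrac12)-\widehat\mu_j\big\|\le s^{-C}\big(1+\|\fh\|+\|e\|\big).
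\end{equation}

We next estimate $e_{j+1/2}$. Suppose that $j$ or $j+1$ is irregular. Then either $\fh\gtrsim1$ at that cell, or $f=0$ and $\widehat W=\delta_0$. In both cases $|e|\lesssim A\fh$.

Suppose that both cells are regular. In \eqref{f}, replace $\psi^{n+1}$ by $\Phi^n(\psi^n)$, and replace $\mu$ in \eqref{Phi} by $\widehat\mu_j$. The error is $O\big(\sum_kA_k\kappa_k+A|\mu-\widehat\mu_j|\big)$. Then replace all values of $W$ in the stencil, at both levels, by $W_j^n$. Also freeze the window cutoff and set $\xi=0$. The error is $O\big(As^{-C}(\fh+|e|)\big)$.

Now $W$ and $t$ are constant. If $t\ne0$, then $\lambda_i(\varphi)+\widehat\mu_i=\lambda_i(\varphi+W)+O(s^2\varpi|W|)$. We expand \eqref{f} about $\varphi+W$, exactly as \eqref{Phi} was expanded about $\varphi$. The diagonal transport terms cancel. The remaining terms of the two expansions are smooth in $(W,t)$, and they give $f=\varrho$ when $W=0$ and $t=1$. Therefore
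\[
|f-\varrho|\lesssim(|W|+1-t)\big(As^2\varpi+|\Delta\psi|^2\big).
\]
Here $1-t\lesssim s^{-p_1}\widehat W+1_{\{|j-X|\ge R/9\}}$. By \eqref{kap} and \eqref{gam},
\[
|\Delta\psi|^2\lesssim A\sum_kA_kN_k\lesssim A^2s^{-p_2}\jp{j-X}^{-1}+\sum_kA_k\kappa_k .
\]
In all cases, then,
\[
|e|\lesssim As^{-C}(\fh+|e|)+A|\mu-\widehat\mu|+\sum_kA_k\kappa_k.
\]
The $\ell^2$ norm of $\kappa_k$ on the mesh is bounded by a constant times its $L^2$ norm. Using \eqref{gb} and Lemma \ref{energy}, we find for $p_3$ large that
\begin{equation}\label{eb}
\|e\|\le As^{-C}(1+\|\fh\|),\qquad1+\fk+\fz\le A^{-1/4}s^{-C}(1+\|\fh\|).
\end{equation}

Sum Proposition \ref{contr} over $n$. By \eqref{hD} and \eqref{eb}, the residual is absorbed when $p_3$ is large. At each level, $\mathcal L^n$ differs from $\sum_jB(j-X^n,U_j^n)$ by $O(R)$. The increments of the latter sum are given by \eqref{diss} and \eqref{balance}. We obtain
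\[
\sum_{n<\bar n}\Big[\cP^n-\sum_{\mathcal W^n}(1-Ks\chi_j^{n+1})d_j^n+c\,\cG^n\Big]\le C_s(R+\bar n/R).
\]

It remains to compare $\cG$ with the dissipation of $U$. At irregular cells, $d_j=g_j$. At regular cells,
\[
d_j\lesssim g_j+s^4\varpi+|\Delta^2\Psi|^2,\qquad|\Delta^2\Psi|\lesssim|\Delta^2\psi|+As^{-C}(\fh+\varpi).
\]
Split $\Delta^2\psi$ by Lemma \ref{second}, and sample it using \eqref{bern}. The terms with $\varpi$ and $\gamma_k$ add up to at most $Cs^3\le s$ at each level. By \eqref{hD} and \eqref{eb}, the other terms have total sum $O(\sum_n\cG^n+1+\bar n/R)$. This proves \eqref{shockineq}.
\end{proof}

\section{Convergence of the scheme}\label{s6}

We now combine the three kinds of fronts. In this section lengths are physical, $R=\delta/\dx$, and $\nu\in(0,\varepsilon)$ is an accuracy parameter. The symbol $o(1)$ refers to the limit $\dx\to0$ followed by $\delta\to0$, with $\nu$ fixed.

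\subsection{Interactions of fronts}

A \emph{configuration} is a finite list of fronts. Front $\alpha$ has a family $i_\alpha$, a signed strength $s_\alpha\neq0$, and a generation $g_\alpha\ge0$. The strengths determine the states $u_0=U_*,u_1,u_2,\dots$ along the Lax curves. Fronts $\alpha<\beta$ \emph{approach} if $i_\alpha>i_\beta$, or if they belong to the same acoustic family and one of them is a shock.

Choose a step function within $\nu$ of $U_0$ in $L^1$, with variation $O(\varepsilon)$. Solve its Riemann problems, and split rarefactions into pieces of strength at most $\nu$. This is the initial configuration, and its fronts have generation zero.

An \emph{interaction} replaces two adjacent approaching fronts, of strengths $s,s'$ and generations $g,g'$, by the solution of their Riemann problem. By Glimm's estimate \cite{Gl,Br}, the total signed strength of each family changes by $O(|ss'|)$. The rules are as follows.
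\begin{itemize}
\item A wave of an incoming family remains a single front and keeps its generation. In a merger it keeps the smaller one.
\item Waves of other families get the generation $g''=\max\{g,g'\}+1$. New rarefactions are split as above.
\item New waves with $2^{g''}>1/\nu$ are discarded. The fronts to their right keep their strengths.
\end{itemize}
Put $\mathfrak m=\min\{|s|,|s'|\}$ if a shock meets a rarefaction of its own family, and $\mathfrak m=|ss'|$ otherwise.

\begin{lemma}\label{ft}
For small $\varepsilon$ and any order of the interactions, $\sum_\alpha|s_\alpha|\lesssim\varepsilon$ and $\sum\mathfrak m\lesssim\varepsilon$. Every rarefaction has strength $O(\nu)$, and the total discarded strength is $O(\nu)$. The numbers of fronts and of interactions are at most some $n_\nu$. In particular, only finitely many configurations can occur.
\end{lemma}

\begin{proof}
Use Glimm's functional with weighted strengths,
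\[
\Upsilon=\sum2^{g_\alpha}|s_\alpha|+C\sum_{\rm approaching}2^{g_\alpha+g_\beta}|s_\alpha s_\beta|.
\]
New waves have weight at most $2\cdot2^{g+g'}$. So the usual argument shows that each interaction lowers $\Upsilon$ by at least $c(\mathfrak m+2^{g+g'}|ss'|)$. This gives the first two bounds and the bound on the discarded strength.

A rarefaction does not grow in a merger. It grows at most by the factor $1+C|s'|$ when a front of strength $s'$ crosses it. Consider the total strength of the fronts of other families that approach it, plus $C\Upsilon$. This quantity never increases, and it drops by $|s'|$ at such a crossing. Hence the total growth factor is bounded.

Identify a merged front with an incoming front of smallest generation. Then two fronts interact at most once. Fronts of generation $g+1$ arise only from pairs of generation at most $g$. Induction on $g$ gives the last claim.
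\end{proof}

\subsection{Motion of the fronts}

We use the weights
\[
a_\alpha=\theta(u_\alpha)\exp\Big(2K_0\sum_{\beta\le\alpha,\ 3\text{-shock}}|s_\beta|-2K_0\sum_{\beta\le\alpha,\ 1\text{-shock}}|s_\beta|\Big).
\]
For $K_0$ large, these are the weights required in Sections \ref{s3} and \ref{s4}, up to a common factor at each front. Shocks get their positions $x_\alpha$ and cutoffs $\chi_\alpha$ from Theorem \ref{shock}. Rarefactions get theirs from Proposition \ref{rar}.

The cutoff of a contact follows the numerical particles, whose speed we do not control. We therefore give each contact a separate, smoothed position. For a small constant $\delta_2$, put
\[
r=\nu+\delta_2^{-1}\max_n\ \dx\sum_{j:\ |U_j^n-U_*|>\delta_2}(1+E_j^n).
\]
Interpolate the mass coordinate $\dx\,Y^n$ linearly, and let $\widetilde Y^n(x)$ be its mean over $(x-r,x+r)$. Then
\[
\partial_x\widetilde Y^n=D_*+O(\delta_2),\qquad\widetilde Y^{n+1}-\widetilde Y^n=-\Delta t\,(D_*v_*+O(\delta_2)).
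\]
A contact moves along the level set $\widetilde Y=\dx\,Y_0$ through its point of birth. Its cutoff is that of Proposition \ref{con}, with this label $Y_0$. Its speed is $v_*+O(\delta_2)$. Every interval of length $2r$ carries mass at least $D_*r$. Hence, for $\delta\ll\nu$, the transition of its cutoff lies within $3r$ of $x_\alpha$.

With these rules, a front of a lower family is always slower than a front of a higher family, by a fixed amount.

The evolution is divided into stages $k=1,2,\dots$. Put $\delta_{(k)}=(80n_\nu^2)^k\delta$. Stage $k$ ends at the first time level at which two adjacent approaching fronts have $x_{\alpha+1}-x_\alpha\le\delta_{(k)}$. A stage may have zero duration. At its end, one such pair interacts, and the fronts are placed as follows.
\begin{itemize}
\item Crossing fronts keep their positions and labels.
\item A merged front takes the position of the stronger incoming front.
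\item New fronts start at the position of an incoming front.
\item Every $1$-shock is then moved left, and every $3$-shock right, by $4n_\nu\delta_{(k)}$. Theorem \ref{shock} is restarted for each shock.
\end{itemize}
The last move is also made initially, with $k=0$.

Positions may thus be slightly out of order. At the start of stage $k$, adjacent gaps are at least $-10n_\nu\delta_{(k-1)}=-\delta_{(k)}/(8n_\nu)$. During the stage, the gap of an adjacent non-approaching pair increases, except for two contacts, whose gap changes by a factor of at most two. So two fronts with an adjacent approaching pair between them, endpoints included, are correctly ordered and at least $\delta_{(k)}/2\ge4\delta$ apart.

This covers a shock and any other front of its family. It also covers any two shocks, except for a $1$-shock followed in the list by a $3$-shock. Those are separated by the last move and then move apart. We conclude that \emph{the shock windows are disjoint, and in the window of a shock $\alpha$ we have $\chi_\beta=1_{\{\beta<\alpha\}}$ for $\beta\neq\alpha$, unless $\beta\sim\alpha$}. Here $\beta\sim\alpha$ means that $i_\beta\ne i_\alpha$ and $|x_\beta-x_\alpha|\le4r$.

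The time that such pairs spend together is controlled by
\begin{equation}\label{near}
\dx\sum_n\sum_{\beta\sim\alpha}|s_\alpha s_\beta|\lesssim\varepsilon^2r+o(1).
\end{equation}
To see this, truncate $x_\beta-x_\alpha$ to $[-5r,5r]$, multiply by $|s_\alpha s_\beta|$, and sum over pairs with $i_\alpha<i_\beta$. The sum is $O(\varepsilon^2r)$. In each step it increases by at least $c\,\dx\sum_{\beta\sim\alpha}|s_\alpha s_\beta|$. At the end of a stage it changes by $O(\varepsilon r\mathfrak m)+o(1)$.

\subsection{The weighted relative entropy}

Let $G_\alpha$ be the jump of front $\alpha$, and define
\[
\mathcal E=\dx\sum_j\Big[a_0\eta(U_j|u_0)+\sum_\alpha\chi_{\alpha,j}G_\alpha(U_j)\Big].
\]
Let $\bar U$ be the step function with the states $u_\alpha$ and with jumps at the ordered points $\max_{\beta\le\alpha}x_\beta$. Let $\mathcal M$ be the maximum of $\nu+\dx\sum_j\eta(U_j|\bar U_j)$ over all stages and all their time levels up to $T$.

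\begin{proposition}\label{close}
For $\varepsilon$ small, $\mathcal M\le C_T\nu+o(1)$.
\end{proposition}

\begin{proof}
Since $|\bar U-U_*|\lesssim\varepsilon\ll\delta_2$, Lemma \ref{coer} gives $r\lesssim\mathcal M$. It also gives
\begin{equation}\label{loc}
\dx\sum_{j\in J}(1+E_j)\lesssim\mathcal M\qquad\text{for every interval $J$ of length $O(r)$}.
\end{equation}
By \eqref{etaE}, $|G_\alpha|\lesssim|s_\alpha|(1+E)$. Each $\chi_\alpha$ differs from the corresponding sharp step only on an interval of length $O(r)$. Thus, with $\bar a$ the step function of the weights,
\begin{equation}\label{equiv}
\mathcal E=\dx\sum_j\bar a_j\eta(U_j|\bar U_j)+O(\varepsilon\mathcal M).
\end{equation}
In particular, $\mathcal E\lesssim\nu+\varepsilon\mathcal M+o(1)$ initially.

{\bf Step 1: time steps.} By \eqref{balance}, the increment of $\mathcal E/\dx$ is
\[
\sum_\alpha\cP_\alpha^n-\sum_j\widetilde a_jd_j+O(\nu^2),\qquad\widetilde a_j=a_0+\sum_\alpha\chi^{n+1}_{\alpha,j}(a_\alpha-a_{\alpha-1})\ge\frac{a_0}2 .
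\]
The term $O(\nu^2)$ is the flux at the right end, where the last state is within $O(\nu)$ of $U_*$.

By Proposition \ref{rar}, the rarefactions produce at most $C\varepsilon\nu+o(1)$. Outside the shock windows, the bound of Proposition \ref{con} for all contacts together is at most $C\varepsilon d_j$ in cell $j$. This is absorbed by $\widetilde a_jd_j$.

Consider the window of a shock $\alpha$, and let $\mathcal X_\alpha=(\sum_{\mathcal W}d_j-|s_\alpha|)_+$. The contact terms there, and the difference between $\widetilde a_j$ and the weight in \eqref{shockineq}, cost at most
\[
C\sum_{\beta\sim\alpha}|s_\beta|\sum_{\mathcal W}d_j\le C\varepsilon\mathcal X_\alpha+C\sum_{\beta\sim\alpha}|s_\alpha s_\beta|.
\]
The first term is absorbed by the term with $c_0$ in \eqref{shockineq}. The second is bounded by \eqref{near}. The right side of \eqref{shockineq}, multiplied by $\dx$, is $o(1)$, because only finitely many strengths and stages occur. Hence the time steps up to any given level add at most $C_T\nu+C\varepsilon^2\mathcal M+o(1)$ to $\mathcal E$.

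{\bf Step 2: ends of stages.} By \eqref{Gneg}, the jump of a $1$-shock is bounded above by a constant. Replacing its cutoff by a larger one, which differs from it on an interval of length $o(1)$, therefore raises $\mathcal E$ by at most $o(1)$. The mirror statement holds for $3$-shocks. This covers the final move of the shocks and the changes in the shape of their cutoffs. It also allows us to give two merging shocks a common cutoff before they interact.

Now resolve the interaction without discarding any wave. Let $\chi_\sharp$ be a sharp step at the position of an incoming front, and let $u_\beta$ be the state to the right of the pair. Apart from terms that do not change, $\mathcal E$ is the sum of
\[
\mathcal E_1=\dx\sum_j\sum_{\alpha\ \rm incoming}(\chi_\alpha-\chi_\sharp)G_\alpha,\qquad\mathcal E_2=\dx\sum_j\Big[\chi_\sharp a_\beta\eta(\cdot|u_\beta)+\sum_{\alpha>\beta}\chi_\alpha G_\alpha\Big].
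\]
The interaction multiplies all weights in $\mathcal E_2$ by the same factor $1+O(\mathfrak m)$. As in \eqref{equiv}, $|\mathcal E_2|\lesssim\mathcal M$.

In $\mathcal E_1$, incoming fronts are replaced by outgoing ones. Group the terms by their cutoff. For each type of wave, $G$ depends smoothly on the left state, the left weight and the strength, and it vanishes at strength zero. By Glimm's estimate, the coefficients of the cutoffs therefore change by a total of $O(\mathfrak m)(1+E)$. In particular, when a shock meets a rarefaction of its family, the weaker front is itself of this size. By \eqref{loc}, $\mathcal E_1$ changes by $O(\mathfrak m\mathcal M)$.

Discarding a wave of strength $s$ changes the summand of $\mathcal E$ by $O(|s|)(1+E)$. By \eqref{apriori}, this changes $\mathcal E$ by at most $C_T|s|$. By Lemma \ref{ft}, the ends of all stages together add at most $C\varepsilon\mathcal M+C_T\nu+o(1)$.

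Combining the two steps with \eqref{equiv} gives $\mathcal M\le C\varepsilon\mathcal M+C_T\nu+o(1)$. The constant $C$ depends only on $\Gamma,\lambda,U_*$. We choose $\varepsilon$ with $C\varepsilon\le\frac12$.
\end{proof}

\subsection{Identification of the limit}

We use the following theorem of Bressan and Guerra \cite[Theorem 1.1]{BG}. Consider a strictly hyperbolic system whose fields are genuinely nonlinear or linearly degenerate, and which has a strictly convex entropy. Then every $L^1$-continuous entropy weak solution with values in the domain of the standard semigroup is a trajectory of that semigroup. The domain contains all $L^1$ perturbations of the constant state with sufficiently small variation.

\begin{proof}[Proof of Theorem \ref{main}]
Proposition \ref{close} and a diagonal argument give step functions $\bar U^{\dx}(t)$ such that
\[
\|\bar U^{\dx}(t)-U_*\|_{L^\infty}+{\rm TV}(\bar U^{\dx}(t))\le C\varepsilon,\qquad\sup_{t\le T}\int\eta(U^{\dx}|\bar U^{\dx})\,dx\to0 .
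\]
By Lemma \ref{coer}(b) and $|q(\cdot|\cdot)|\le\eta(\cdot|\cdot)$, the values of $U,F,\eta,q$ at $U^{\dx}$ and at $\bar U^{\dx}$ differ by quantities that tend to zero in $L^1$, uniformly in time.

By Helly's theorem, the functions $\bar U^{\dx}(t)$ lie in a fixed compact subset of $L^1$. By \eqref{lf} and \eqref{apriori}, the functions $U^{\dx}$ are asymptotically equicontinuous in time in the sense of distributions. On the compact set, this topology coincides with that of $L^1$. Hence every sequence $\dx\to0$ has a subsequence that converges in $L^1$, uniformly on $[0,T]$. Its limit is $L^1$-continuous, has variation at most $C\varepsilon$, and takes the initial value $U_0$.

The fluxes and entropies converge as well. Passing to the limit in \eqref{lf} and \eqref{diss} shows that the limit is an entropy weak solution. By \cite{BG}, it is the semigroup solution $U$. Since the limit is unique, the whole family converges.
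\end{proof}

\section{Conclusions}\label{s7}

We proved that the IRP Lax--Friedrichs scheme converges to the entropy solution of the one-dimensional RHD equations, for all data of small variation and every fixed CFL number below one. No stability assumption on the numerical solution was needed. Causality gave a relative entropy that controls all states, and the minimum entropy principle controlled the rarefactions. The damped corrector removed the error caused by resonance between shocks and the mesh.

The proof gives no convergence rate, and it does not bound the amplitude or the variation of the numerical solution. It does not cover large data, several space dimensions, or the high-order IRP schemes. The construction in Sections 5.1--5.3 uses only the local structure of a weak extremal shock, so it may be useful for other systems.

\end{document}
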